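\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{con}{Construction}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The structure of large families with bounded matching number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H os gave two constructions of large $k$-graphs on $n$ vertices with matching number $s$: a cover and a clique. We show that every $k$-graph with this matching number and nearly as many edges is essentially contained in one of them. We then determine exactly the maximum size of such a $k$-graph contained in neither. It is attained by one of three constructions. Both results hold for all $n\ge k(s+1)$ once $k$ and $s$ exceed an absolute constant, with no relation between $k$ and $s$. This gives a Hilton--Milner theorem for the matching problem on both sides of the transition from clique to cover, and at the transition itself.
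\end{abstract}

\section{Introduction}
A {\em $k$-graph} $F$ is a family of $k$-subsets, called edges, of $[n]$. Let $\nu(F)$ be the largest number of pairwise disjoint edges, and $\tau(F)$ the least number of vertices meeting all edges. For $n\ge k(s+1)$ there are two obvious ways to ensure $\nu(F)\le s$.

\begin{con}
A {\em cover} consists of all $k$-sets meeting a fixed $s$-set. Its size is $em(n,k,s)=\binom nk-\binom{n-s}k$. A {\em clique} consists of all $k$-subsets of a fixed set of $k(s+1)-1$ vertices. Its size is $cl(k,s)=\binom{k(s+1)-1}k$.
\end{con}

Let $M(n,k,s)$ be the larger of these sizes. Erd\H os~\cite{E} conjectured that $\nu(F)\le s$ implies $|F|\le M(n,k,s)$. Frankl~\cite{F13} proved this for $n\ge(2s+1)k-s$, and Frankl and Kupavskii~\cite{FK22} for $n\ge\frac53sk-\frac23s$ and large $s$. For $n$ very close to $k(s+1)$ and $s$ large in terms of $k$, see~\cite{F17,KK}. After work of Cao, Liu and Zhang~\cite{CLZ}, Chi, Sun and Wang~\cite{CSW} recently proved the conjecture for all $n$ when $k$ is fixed and $s\ge s_0(k)$.

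The structure of families just below the maximum was first studied for $s=1$.

\begin{theorem}[Hilton--Milner \cite{HM}]\label{hm}
If $n>2k$, $\nu(F)=1$ and $\tau(F)>1$, then $|F|\le\binom{n-1}{k-1}-\binom{n-k-1}{k-1}+1$.
\end{theorem}

\begin{con}
The $k$-graph $HM_1$ consists of all $k$-sets meeting $[s-1]$, the set $A=[s+1,s+k]$, and all $k$-sets that contain $s$ and meet $A$. Its size is
$$hm_1=em(n,k,s)-\binom{n-s-k}{k-1}+1.$$
\end{con}

Bollob\'as, Daykin and Erd\H os~\cite{BDE} proved that for $n>2k^3s$ this is the largest family with $\nu\le s<\tau$. Kostochka and Mubayi~\cite{KM} described all families of somewhat smaller size, for $k,s$ fixed and $n$ large. A linear range was reached in~\cite{FK19}.

\begin{theorem}[Frankl--Kupavskii \cite{FK19}]\label{fk}
Let $k\ge3$ and $n\ge(2+o(1))sk$, where $o(1)$ refers to $s\to\infty$. If $\nu(F)\le s<\tau(F)$, then $|F|\le hm_1$.
\end{theorem}

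For fixed $k$ and $s\ge s_0(k)$, Chi, Sun and Wang~\cite{CSW} also proved a stability theorem and two results of Hilton--Milner type. One excludes covers. The other excludes cliques, in a range of $n$ that ends below the transition. Their reduction to fractional matchings uses hypergraph regularity, so it needs $s$ to be very large compared with $k$.

In this paper we remove every relation between $k$ and $s$, and we exclude covers and cliques simultaneously.

\section{Results}
Throughout, we write
$$r=s+1,\qquad j=n-rk+1,$$
so that $j$ is the number of vertices outside a clique. Our first result is the approximate structure theorem. Its hypothesis $n\ge Cs$ is automatic when $k\ge C$.

\begin{theorem}\label{stab}
For every $\eps>0$ there are $\eta>0$ and $C$ with the following property. Let $s\ge C$ and $n\ge\max\{Cs,k(s+1)\}$. If $F$ is an $n$-vertex $k$-graph with $\nu(F)\le s$ and $|F|\ge(1-\eta)M(n,k,s)$, then some cover or clique contains all but at most $\eps M(n,k,s)$ edges of $F$.
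\end{theorem}

For the exact result we need two more constructions. Let $W=[rk-2]$.

\begin{con}
The $k$-graph $HM_2$ consists of all $k$-subsets of $W$, all sets $B\cup\{rk-1\}$ where $B\subset W$ meets $[k-1]$, and the sets $[k-1]\cup\{y\}$ with $y\ge rk$. Its size is
$$hm_2=cl(k,s)-\binom{sk-1}{k-1}+j.$$
\end{con}

\begin{con}
The $k$-graph $HM_3$ consists of all $k$-subsets of $W$ and all $k$-sets that contain $1$ and have exactly one vertex outside $W$. Its size is
$$hm_3=\binom{rk-2}k+(j+1)\binom{rk-3}{k-2}.$$
\end{con}

In both, $r$ disjoint edges would include two edges that leave $W$, and any two such edges intersect. So all three $HM_i$ have matching number $s$, and none lies in a cover or a clique.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following holds for all $k,s\ge C$ and $n\ge k(s+1)$. If $F$ is an $n$-vertex $k$-graph with $\nu(F)\le s$ that is contained in no cover and in no clique, then
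$$|F|\le\max\{hm_1,hm_2,hm_3\}.$$
\end{theorem}

All three terms are needed. Put $\delta_0=1-\ln(e-1)=0.4586\ldots$, so that $e^{-\delta_0}=1-1/e$. Let $s\to\infty$, $j/s\to\delta$ and $k/s\to\lambda>0$. If $\delta>\delta_0$, then $HM_1$ is the largest. If $\delta<\delta_0$, then $HM_2$ is the largest when $e^{-\lambda}<1-\delta$, and $HM_3$ is the largest when $e^{-\lambda}>1-\delta$.

For $n\le r(k+\frac12)$ we have $hm_2,hm_3<cl(k,s)$. For larger $n$ we have $hm_2,hm_3\le cl(k,s)+\binom{n-1}{k-1}<hm_1$. This gives the following.

\begin{corollary}\label{cor}
Let $k,s\ge C$, $n\ge k(s+1)$ and $\nu(F)\le s$. If $\tau(F)>s$, then $|F|\le\max\{hm_1,cl(k,s)\}$. In particular, $|F|\le M(n,k,s)$ always holds, with equality only for covers and cliques.
\end{corollary}

The first assertion settles, for large $k$ and $s$, the Hilton--Milner form of the matching conjecture proposed by Frankl and Kupavskii~\cite{FK22}.

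Alon et al.~\cite{A} connected matchings with tail bounds for weighted sums, and the proofs in~\cite{CLZ,CSW} follow that route. We obtain the weights differently. By deleting edges, we show that the vertex degrees of an extremal family are themselves a near-optimal fractional cover. This extra information gives a short proof of the tail bound we need.

\section{Matchings in dense families}
We argue along sequences of families and pass to subsequences without comment. The {\em density} of a $k$-graph on a set $U$ is the proportion of $k$-subsets of $U$ that are edges. The {\em link} of a vertex $v$ is $\{B: v\notin B,\ B+v\in F\}$. A {\em rainbow matching} of $H_1,\dots,H_m$ consists of disjoint sets $B_i\in H_i$.

A family is {\em shifted} if replacing a vertex of an edge by a smaller vertex outside the edge always gives an edge. The usual shifts keep $|F|$, do not increase $\nu(F)$, and eventually make $F$ shifted~\cite{F87}. Restricting a shifted family to an initial segment does not lower its density. We also use the following fact.

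\smallskip
\noindent$(*)$ {\em If $H_1,\dots,H_m$ are shifted, $B_i\in H_i$, and $\sum_i|B_i\cap[x]|\le x$ for all $x$, then the $H_i$ have a rainbow matching whose union is an initial segment.}

\smallskip
\noindent To see this, list the vertices of all $B_i$ in increasing order, with repetitions, and replace the $x$-th by $x$.

For a function $f$ on the $k$-subsets of an $N$-set, define the {\em weights} $w_v=\E[f(B)\mid v\in B]-\E f$, and put $L(B)=\sum_{v\in B}w_v$. Then $\sum_v w_v=0$ and $\E[Lf]=\frac kN\sum_v w_v^2\le\operatorname{Var}f$. For an $a$-set $A$, let $Tf(A)$ be the mean of $f$ over the $k$-sets disjoint from $A$. Norms are $L^2$ norms for uniform probability measures.

\begin{lemma}\label{spec}
Let $a,k\le N/3$ and $\rho^2=ak/((N-a)(N-k))$. Then

{\rm(i)} $\|Tf-\E f\|\le\rho\|f\|$.

\noindent If $a=k$, and $w^A$ denotes the weights of $f$ restricted to the complement of $A$, then also

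{\rm(ii)} $\|Tf-\E f+\rho\frac{N-1}{N-k}L\|\le\rho^2\|f\|$;

{\rm(iii)} $\E_A\frac kN\sum_{v\notin A}(w_v^A-w_v)^2=O(\rho^2)\|f\|^2$.
\end{lemma}

\begin{proof}
Functions on $k$-sets split into orthogonal levels $d=0,\dots,k$. These are non-isomorphic irreducible $S_N$-modules, and level $d$ is generated by $P_d=\prod_{i\le d}(x_{2i-1}-x_{2i})$, where $x_v$ indicates $v\in B$ (see~\cite{Fil}). So an invariant quadratic form can be bounded by testing it on each $P_d$. With falling factorials,
$$TP_d=(-1)^d\frac{(k)_d}{(N-a)_d}P_d,\qquad\|P_d\|^2=2^d\frac{(k)_d(N-k)_d}{(N)_{2d}}.$$
Thus $T$ has norm at most $\rho^d$ on level $d$. The level $1$ part of $f$ is $\frac{N-1}{N-k}L$. This proves (i) and (ii).

On level $1$, we have $w_v^A=(1+O(\rho^2))w_v+O(|f(A)|/N)$, which gives (iii). Let $f=P_d$ with $d\ge2$, so $w=0$. Then $w^A=0$ unless $A$ splits all $d$ pairs, or splits $d-1$ of them and avoids the last. In both cases $\sum_v(w^A_v)^2\le2d\rho^{2d-2}$, and in the second $2d$ may be replaced by $2$. The first case has probability $\|P_d\|^2$, and the second at most $\frac{dN}{2(k-d+1)}\|P_d\|^2$. So the left side of (iii) is at most $(2d+d^2)\rho^{2d-2}\|P_d\|^2$.
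\end{proof}

The next lemma is what makes our bounds independent of $k$. It is a discrete relative of Ehrhard's inequality~\cite{Eh}, and the potential is modelled on stochastic proofs of that inequality such as~\cite{vH}.

\begin{lemma}\label{ehr}
There is a constant $C_0$ with the following property. Let $G_1,\dots,G_m\subset[m]^k$ have densities $x_i>0$. Suppose that all $x_i\ge0.6$, or that $\sum\ln(1/x_i)\le m/C_0$. Then there are $A_1,\dots,A_m\in[m]^k$, any two of which differ in every coordinate, with total Hamming distance
$$\sum_i\operatorname{dist}(A_i,G_i)\le C_0\sum_i\ln(1/x_i).$$
\end{lemma}

\begin{proof}
Fix a large constant $R$ and put $h(u)=\max\{u,-R\}$. Define an increasing bijection $\psi:(-\infty,R]\to(0,1]$ by $\psi''=-h\psi'$. As $R\to\infty$ we have $\psi(0)\to1/2$, so we may assume $u_*:=\psi^{-1}(0.6)>0$. Since $\psi'/\psi$ is bounded below, $R-\psi^{-1}(x)=O(\ln(1/x))$.

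Let $\eta>0$ be a small constant. We choose the $A_i$ one coordinate at a time and put
$$u_i=\psi^{-1}\bigl(\E\,\psi(R-\eta\operatorname{dist}(A_i,G_i))\bigr),$$
where the coordinates not yet chosen are uniformly random. Initially $u_i\ge\psi^{-1}(x_i)$, so $\sum u_i\ge mu_*$ if $C_0$ is large. At the end $u_i=R-\eta\operatorname{dist}(A_i,G_i)$. It therefore suffices to choose each coordinate so that $\sum u_i$ does not decrease.

Let $g_i(v)$ be the change in $u_i$ if the next coordinate of $A_i$ is $v$. As $h$ is increasing, $x\mapsto\psi(\psi^{-1}(x)-\eta)$ is convex. By Jensen's inequality, any two values of $g_i$ differ by at most $\eta$. Write $g_i=\E g_i+\bar g+e_i$, where $\bar g$ is the average of the centred functions $g_i-\E g_i$. Taylor's formula in the identity $\E_v\psi(u_i+g_i(v))=\psi(u_i)$ gives
$$\E g_i=c_i\|\bar g+e_i\|^2,\qquad c_i=h(u_i)/2+O(\eta).$$
For small $\eta$ we have $|c_i|\le R$ and $\sum c_i\ge mu_*/4$, because $h(u)\ge u$. Hence
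$$\sum\E g_i\ge\frac{mu_*}4\|\bar g\|^2-R\sum\bigl(2\|\bar g\|\|e_i\|+\|e_i\|^2\bigr)\ge-\Bigl(R+\frac{4R^2}{u_*}\Bigr)\sum\|e_i\|^2.$$
The matrix with entries $\frac1m(1+e_i(v)/2\eta)$ is doubly stochastic. By Birkhoff's theorem, some permutation $\pi$ satisfies
$$\sum g_i(\pi(i))\ge\sum\E g_i+\frac1{2\eta}\sum\|e_i\|^2.$$
This is nonnegative for small $\eta$.
\end{proof}

\begin{lemma}\label{match}
Let $G,H$ be shifted $k$-graphs on $[N]$, and let $m$ be large.

{\rm(a)} If $N\ge mk+t$ with $t\ge C_0m$, and $H$ has density at least $0.6$ on $[t+1,t+mk]$, then $\nu(H)\ge m$.

{\rm(b)} For each $\beta\in(0,\frac12)$ there is $c>0$ such that the following holds. Let $N\ge mk+\beta m$ and $z\le m$. Suppose that, after the first $t=\lfloor\beta m\rfloor$ vertices are deleted, $G$ has density $x\ge\beta/m$ and $H$ has density $1-d$, where $d+\frac zm\ln\frac2x\le c$. Then there is a matching with $z$ edges from $G$ and $m-z$ edges from $H$.
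\end{lemma}

\begin{proof}
In (b) we may assume $N=t+mk$. Partition $[t+1,t+mk]$ at random into $k$ blocks of size $m$, and identify the transversals with $[m]^k$. In (a), choose a partition on which $H$ has density at least $0.6$.

In (b), let $X$ be the density of $G$ among the transversals. It is the conditional expectation of the proportion of edges of $G$ in a uniformly random perfect matching. By Lemma~\ref{spec}(i), $\E X^2\le x^2+3x/m$. So $\PP(X\ge x/2)\ge\beta/16$ by the Paley--Zygmund inequality. By Markov's inequality, some partition has $X\ge x/2$ and gives $H$ density at least $1-32d/\beta$.

In either case Lemma~\ref{ehr} yields disjoint transversals $A_i$ and edges $B_i\subset[t+1,t+mk]$ of the required families with $\sum|B_i\setminus A_i|\le t$. The $B_i$ satisfy the condition in $(*)$.
\end{proof}

When applying (b), note that deleting the first $t$ vertices lowers a density by at most $\beta$. It multiplies the density of non-edges by at most $3$.

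\section{Proof of Theorem \ref{stab}}
Fix $\delta\ge\delta_0$. Consider sequences of $k$-graphs with $\nu(F)<r$, where $k,r\to\infty$ and $j/r\to\delta$. Put $p=k/n\sim1/r$. Covers have limit density $1-1/e$, and cliques have limit density $e^{-\delta}\le1-1/e$. Let $\mu$ be the supremum of all limit densities. It is attained, by a diagonal argument, and a sequence attaining it is called {\em extremal}. Put $\alpha=1-\mu\le1/e$.

\begin{proposition}\label{crit}
We have $\mu=1-1/e$. In every extremal sequence, all but $o(\binom nk)$ edges lie in one cover or one clique.
\end{proposition}

Given an extremal sequence, let $w_v$ and $L$ be the weights of the indicator of $F$ and their sum. Let $-\gamma(\beta)$ be the limit of the $\lceil\beta r\rceil$-th smallest weight, and put $\gamma=\lim_{\beta\to0}\gamma(\beta)\in[0,1]$.

\begin{lemma}\label{stat}
All but $o(\binom nk)$ edges $A$ of $F$ satisfy $L(A)\ge\delta\gamma-o(1)$.
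\end{lemma}

\begin{proof}
Suppose not. Then for some $\kappa>0$ the edges with $L\le\delta\gamma-\kappa$ have density at least $2\kappa$. Choose $\beta$ so that the set $Y$ of the $\lceil\beta r\rceil$ lightest vertices has all weights at most $-\gamma+\kappa/(10\delta)$. Among those edges there is a family $H$ of density at least $\kappa$ on which $|L(A)|$ and $|A\cap Y|$ are bounded. Let $\eps>0$ be small. The implied constants below do not depend on $\eps$.

We delete the vertices of $\lfloor\eps r\rfloor$ disjoint members of $H$, one member at a time. Let $w',L'$ refer to the current restriction of $F$. We ensure that each step changes the density of $H$ by $O(1/r)$, and changes the weight vector by $O(1/r)$ in the norm $(p\sum a_v^2)^{1/2}$. Then $H$ keeps density at least $\kappa/2$. On the remaining $k$-sets, $L'-L$ has mean $O(\eps)$ and variance $O(\eps^2)$.

By Lemma~\ref{spec} and Chebyshev's inequality, we can choose the next $A\in H$ so that both bounds on the changes hold, $L'(A)\le\delta\gamma-3\kappa/4$, and the error in Lemma~\ref{spec}(ii) at $A$ is $O(r^{-2})$. Deleting $A$ lowers the density of $F$ by at most $(\delta\gamma-\kappa/2)/r$. So the density at the end is at least $\mu-\eps(\delta\gamma-\kappa/2)-o(1)$.

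The surviving part $Y'$ of $Y$ has size $(\beta-O(\eps))r$, and its average current weight is at most $-\gamma+\kappa/(10\delta)+O(\eps)$. Delete a uniformly random subset of $Y'$ of size $\lambda|Y'|=\lfloor\eps\delta r\rfloor$. A $k$-set with $X$ vertices in $Y'$ survives with probability $1-\lambda X+O(\lambda^2X^2)$. So the expected density of $F$ increases by
$$-\lambda\operatorname{Cov}(1_F,X)+O(\eps^2)\ge\eps(\delta\gamma-\kappa/5).$$
We have replaced $(r,j)$ by $(1-\eps+o(1))(r,j)$ and obtained limit density greater than $\mu$, a contradiction.
\end{proof}

Next we prove the tail bound. It is a form, for $k=\infty$, of the inequality conjectured in~\cite{LMS} and proved in~\cite{CSW}; see also~\cite{FH}. We need its equality cases in the limit, so we give an independent proof under hypotheses that extremal families satisfy. Write $x_-=\max\{-x,0\}$.

\begin{lemma}\label{tail}
Let $0<\alpha\le1/e$, $\gamma\ge0$ and $\theta=\delta_0\gamma$. Let $\Pi$ be a finite nonzero measure on $[-\gamma,\alpha]$ with $\Pi(\{-\gamma\})\ge\delta_0\gamma^2$. Put
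$$K(t)=\theta t+\int\frac{e^{-tx}-1+tx}{x^2}\,d\Pi(x),\qquad b(t)=\int e^{tx_-}\,d\Pi(x),$$
and let $S$ be the infinitely divisible variable with $\E e^{t(\theta-S)}=e^{K(t)}$. Suppose that
\begin{equation}\label{three}
\PP(S<\theta)\le\alpha,\qquad\int_{-\infty}^0e^{-K}b\le\alpha,\qquad\int_0^\infty e^{-K}b\ge1-\alpha.
\end{equation}
Then either $\Pi$ is the point mass $\delta_0\gamma^2$ at $-\gamma$, or $\alpha=1/e$ and $\Pi$ is the point mass $\alpha^2$ at $\alpha$.
\end{lemma}

\begin{proof}
In this proof $\delta$ means $\delta_0$. Let $\sigma^2$ be the total mass of $\Pi$, and assume that the first alternative fails.

{\bf Step 1: $\sigma^2\ge3\gamma^2$.} We may assume $\gamma>0$. Write $S=\theta-\gamma P+S'$, where $P$ is Poisson with mean $\delta$. The independent variable $S'$ is centred and corresponds to the remaining measure $\Pi'$, of mass $\sigma_1^2=\sigma^2-\delta\gamma^2>0$. Put $q=\PP(S'<0)>0$ and $m=\E S'_-=\E S'_+$. Since $\PP(P=i)\le\delta e^{-\delta}$ for $i\ge1$,
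$$1/e\ge\PP(S'<\gamma P)\ge e^{-\delta}q+(1-e^{-\delta})-\delta e^{-\delta}m/\gamma.$$
As $1-e^{-\delta}=1/e$, we get $m/q\ge\gamma/\delta$.

We use the Stein identity $\E S'f(S')=\int x^{-1}\E[f(S'+x)-f(S')]\,d\Pi'$ for Lipschitz $f$ (see~\cite{AH}). Put $I=\int_{x<0}\PP(0\le S'<|x|)\,d\Pi'$. Increasing Lipschitz approximations of $-1_{z<0}$ give $m\ge I/\gamma$. The choice $f(z)=\min\{z,0\}$ gives $\E(S'_-)^2\le\sigma_1^2q+I$. By Cauchy--Schwarz, $m^2\le q(\sigma_1^2q+\gamma m)$. Hence $\sigma_1^2\ge\frac mq(\frac mq-\gamma)\ge(\delta^{-2}-\delta^{-1})\gamma^2$, and $\delta+\delta^{-2}-\delta^{-1}>3$.

{\bf Step 2: an upper bound on $\sigma$.} Rescale $x$ by $\alpha$, so that the support lies in $[-g,1]$ with $g=\gamma/\alpha$, and the mass is $v=\sigma^2/\alpha^2$. Let $a$ be the proportion of the mass on $x<0$. Then $\delta g^2\le av$ and $3g^2\le v$. Put $\phi(t)=e^{-t}-1+t$. The integrand in $K$ is monotone in $x$, and $b(-t)\ge ve^{-agt}$ for $t\ge0$ by Jensen's inequality. So the second inequality in \eqref{three} gives
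\begin{equation}\label{left}
1\ge v\int_0^\infty\exp\bigl((\delta-a)gt-v(1-a)\phi(-t)-vat^2/2\bigr)\,dt.
\end{equation}
If $Q$ is strictly convex with $Q(0)=0$ and $c\ge0$, the substitution $t\mapsto t/v$ shows that
\begin{equation}\label{mono}
v\int_0^\infty e^{-ct-vQ(t)}\,dt\quad\text{is strictly increasing in }v.
\end{equation}

If $a\le\delta$, then \eqref{left} gives $v\int_0^\infty e^{-v\phi(-t)}dt\le1$. Equality holds at $v=1$, so $v\le1$.

Suppose $a>\delta$ and $v\ge1$. Substitute $t\mapsto t/\sqrt v$ in \eqref{left} and use $v\phi(-t/\sqrt v)\le\phi(-t)$. Then apply Jensen's inequality with $t$ distributed as the absolute value of a standard Gaussian. We have $\E t/\sqrt3<0.477$ and
$$\E[\phi(-t)-t^2/2]=2\sqrt e\,\Phi(1)-\tfrac32-\sqrt{2/\pi}<0.477,$$
where $\Phi$ is the normal distribution function. Therefore $1\ge\sqrt{\pi v/2}\,e^{-0.477(1-\delta)}$, and $v\le1.07$. In all cases $g<1$.

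{\bf Step 3: the right half-line.} Let $K_-$ be the contribution of $x<0$ to the integral in $K$, and put $K_0(t)=\delta gt+v(1-a)\phi(t)$. For $t\ge0$ we have $K\ge K_0+K_-$, $K_-\ge vat^2/2$ and $b\le v+gK_-'$. Also $gK_0'\le\delta g^2+gv(1-a)\le v$. Put $Q_a=(1-a)\phi+at^2/2$. The third inequality in \eqref{three} gives
\begin{align}
e-1\le\frac{1-\alpha}\alpha&\le\int_0^\infty e^{-K_0-K_-}(v+gK_-')=g+\int_0^\infty e^{-K_0-K_-}(v-gK_0')\notag\\
&\le g+\int_0^\infty e^{-\delta gt-vQ_a}(v-gK_0')=v\int_0^\infty(1+agt)e^{-\delta gt-vQ_a}.\label{right}
\end{align}

If $a\le\delta$, the last expression is at most $v\int_0^\infty e^{-v\phi}\le\int_0^\infty e^{-\phi}=e-1$. So equality holds throughout. This forces $g=a=0$, $v=1$, $\alpha=1/e$ and $K=\phi$, which is the second alternative.

If $a>\delta$, then \eqref{right} is at most $g+(v-\delta g^2)\int_0^\infty e^{-\delta gt-vQ_\delta}$. By \eqref{mono} we may replace $v$ by $1.07$. Put $y=g/\sqrt{1.07}$ and rescale $t$, using $v\phi(t/\sqrt v)\ge\phi(t)$. The bound becomes
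$$1.035\Bigl(y+(1-\delta y^2)\int_0^\infty e^{-\delta yt-Q_\delta}\,dt\Bigr).$$
By convexity, $\int_0^\infty e^{-Q_\delta}\le\delta\sqrt{\pi/2}+(1-\delta)(e-1)<1.51$. Since $e^{-Q_\delta}\le1$, the last displayed integral is at most $\int_0^{1.51}e^{-\delta yt}dt\le1.51/(1+0.345y)$. Finally,
$$y+\frac{1.51-0.69y^2}{1+0.345y}\le1.65,$$
since this is equivalent to $0.43075y-0.345y^2\le0.14$. But $1.035\cdot1.65<e-1$, a contradiction.
\end{proof}

\noindent{\bf Proof of Proposition \ref{crit} for shifted families.} For $N\ge rk$, let $F^N$ consist of the sets $\{a_1<\dots<a_k\}\subset[N]$ such that $\{\min(a_i,rk-k+i):i\le k\}\in F$. This family is shifted and agrees with $F$ on $[rk]$, so $\nu(F^N)<r$ by $(*)$. Since $F\subset F^n$, we may assume $F=F^n$. The vertices from $rk$ on are then interchangeable, and we call them {\em twins}.

The weights are nonincreasing, and the twins have weight $-\gamma+o(1)$. Let $\Pi$ be the weak limit of the measures that put mass $pw_v^2$ at $w_v$ for each $v$, and let $\sigma^2$ be its total mass. It is supported on $[-\gamma,\alpha]$, and $\Pi(\{-\gamma\})\ge\delta\gamma^2$.

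{\bf Claim 1.} $\sigma>0$.

Suppose $\sigma=0$, and let $t=\lceil C_0r\rceil$. Let $\pi(x,y)$ be the limit density of $F$ among sets with $x$ vertices in $[t]$ and $y$ twins. It is nondecreasing in $x$ and nonincreasing in $y$. For a random $k$-set these two counts converge to independent Poisson variables. The covariance of $1_F$ with either count is a sum of $O(r)$ terms $pw_v$, so it tends to $0$. Hence $\pi\equiv\mu$. So $F^{t+rk}$ has limit density $\mu>0.6$ on $[t+1,t+rk]$, contradicting Lemma~\ref{match}(a). This proves the claim. In particular $\alpha>0$, as $\sigma^2\le\alpha\mu$.

{\bf Claim 2.} The inequalities \eqref{three} hold.

Put $Z=\theta-L$. By Lemma~\ref{stat}, deleting $o(\binom nk)$ edges leaves a shifted family on which $Z\le o(1)$. Let $f$ be its indicator. Its weights $w^*$ satisfy $p\sum(w_v^*-w_v)^2=o(1)$. Put $G=e^{tZ}f$ and $C(t)=\E G$. All exponential moments of $L$ are bounded, by comparison with sampling with replacement~\cite{Ho}. The estimates below are uniform for bounded $t$.

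Since $\sum_{u\in A,v\notin A}(w_u-w_v)=nL(A)$, we have
\begin{equation}\label{swap}
\E[LG]=c\sum_{\{u,v\}}(w_u-w_v)\,\E_B\bigl[G(B+u)-G(B+v)\bigr],\qquad c=\frac{k(n-k)}{n^2(n-1)},
\end{equation}
where $B$ is a random $(k-1)$-set avoiding $u,v$. Name each pair so that $|w_u|\ge|w_v|$, put $x=w_u-w_v$, and give the pair mass $cx^2$. The total mass tends to $\sigma^2$, and the pairs with $v$ in any given set of $o(n)$ vertices have mass $o(1)$. For each $\eps>0$, only $O(r)=o(n)$ vertices have $|w_v|>\eps$. It follows that the distribution of $x$ under this mass converges to $\Pi$. Now write
$$G(B+u)-G(B+v)=(e^{-tx}-1)G(B+v)+e^{tZ(B+u)}\bigl(f(B+u)-f(B+v)\bigr).$$

Since $\operatorname{Var}G=O(1)$, all but $o(n)$ vertices have weight $o(1)$ with respect to $G$. So $\E_BG(B+v)=C(t)+o(1)$ outside pairs of mass $o(1)$, and it is always bounded. The first term therefore contributes $(\theta-K'(t))C(t)+o(1)$ to \eqref{swap}.

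Let $J(t)$ be the contribution of the second term. By shiftedness, $x(f(B+u)-f(B+v))\ge0$. When it is positive, $Z(B+u)\le x_-+o(1)$. Moreover, $\E_B[f(B+u)-f(B+v)]=\frac{n-1}{n-k}(w_u^*-w_v^*)$. Hence $J(t)\le b(t)+o(1)$ for $t\ge0$, and $J(t)\ge b(t)-o(1)$ for $t\le0$.

As $C'=\theta C-\E[LG]$, we have shown that
$$(Ce^{-K})'=-e^{-K}J+o(1).$$
The same computation with $f\equiv1$ gives $\E e^{tZ}\to e^{K(t)}$. So $L$ converges in distribution to $S$, and the first inequality in \eqref{three} follows from Lemma~\ref{stat}. We have $C(0)\to\mu$ and $Ce^{-K}\le1+o(1)$. Also $C(t)\le1+o(1)$ for $t\ge0$, while $K(t)\to\infty$ as $t\to\infty$. Integrating over $[-T,0]$ and $[0,T]$, and letting $T\to\infty$, gives the other two inequalities. This proves the claim.

Now apply Lemma~\ref{tail}. In its first case, $\delta=\delta_0$ and $\delta_0\gamma^2=\sigma^2=\lim\E[L1_F]\ge\delta_0\gamma\mu$. So $\gamma\ge\mu$, and the link of a twin has density $o(1)$. Thus almost all edges lie in $[rk-1]$, and $\mu=1-1/e$. In the second case, $\mu=1-1/e$ and $(1+o(1))r$ vertices have weight $\alpha+o(1)$, that is, links of density $1-o(1)$. So $F$ contains almost all of the cover of $[s]$, which already accounts for its density.\qed

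\medskip
\noindent{\bf Proof of Proposition \ref{crit} in general.} Shifting shows that $\mu=1-1/e$. Let $\Delta(F)$ be the least density of the edges of $F$ outside a cover or clique. Suppose an extremal sequence has $\Delta\ge\eps_0$, where $\eps_0$ is a small constant. One shift changes $\Delta$ by at most $p$, and the fully shifted family has $\Delta=o(1)$. Stopping the shifting at the right moment, we may assume $\Delta\to\eps_0$.

If $F$ is this close to a clique, the vertices outside it have average weight at most $-\mu+O(\sqrt{\eps_0})$, so $\gamma>0$. If $F$ is this close to a cover, its $s$ special vertices have average weight at least $\alpha-O(\sqrt{\eps_0})$. In either case there is $c>0$ such that, for all small $\beta$, the set $X$ of the $\lfloor\beta r\rfloor$ heaviest vertices has average weight at least $c-\gamma$.

Any $rk$ vertices outside $X$ omit $X$ and $j-1-|X|$ other vertices. So their total weight is at most $j\gamma-c|X|+o(r)$. Hence
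$$F'=\{A:A\cap X=\emptyset,\ L(A)\ge\delta\gamma-c\beta/2\}$$
has $\nu(F')<r$. It is shifted when the vertices are ordered by decreasing weight, with $X$ moved to the end. By Lemma~\ref{stat}, $F\setminus F'$ has density at most $\beta+o(1)$. Let $\beta\to0$ slowly. Then $F'$ is extremal and shifted, so $\Delta(F')\to0$. This gives $\Delta(F)\to0$, a contradiction.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{stab}.} If the theorem fails for some $\eps$, there are counterexamples with $s\to\infty$, $n/s\to\infty$ and $|F|\ge(1-o(1))M$. If $j/r\to\delta<\infty$, then $k\to\infty$. For $\delta\ge\delta_0$ apply Proposition~\ref{crit}. For $\delta<\delta_0$, first add isolated vertices until $j=\lceil\delta_0r\rceil$; this changes $M$ by a factor $1+o(1)$.

Suppose $j/r\to\infty$. Choose $k'>k$ with $2r<n-rk'+1\le3r$, and let $F'$ consist of the $k'$-sets that contain an edge. Then $\nu(F')\le s$. By the Kruskal--Katona theorem, any $em(n,k,x)$ sets of size $k$ are contained in at least $em(n,k',x)$ sets of size $k'$. Since $|F|\ge em(n,k,(1-o(1))s)$, the sequence $F'$ is extremal. Cliques are too small here, so almost all edges of $F'$ meet some $s$-set $X$. If $\eps M$ edges of $F$ avoided $X$, the same theorem on $[n]\setminus X$ would give $\Omega(\binom n{k'})$ edges of $F'$ avoiding $X$. This is a contradiction.\qed

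\section{Proof of Theorem \ref{main}}
We begin with three lemmas. In the first two, $m\to\infty$ and $\kappa\in(0,\frac12)$ is fixed. The families $H_1\supset\dots\supset H_m$ are shifted $k$-graphs on $[N]$ with densities $x_i$.

\begin{lemma}\label{block}
Let $a\le2k$ and $N-a\ge mk+m/5$. Suppose $x_m\ge\kappa$ and $\Lambda=\sum_{i\le m}(1-x_i)=o(m)$. Then for all but an $O(\min\{1,\Lambda\}/m^2)$ proportion of the $a$-sets $A$, there is a rainbow matching avoiding $A$.
\end{lemma}

\begin{proof}
Put $z=\lceil\sqrt{m\Lambda}\rceil=o(m)$, so that $x_{m-z}\to1$. Let $c'>0$ be a small constant. Apply Lemma~\ref{spec}(i) to the non-edges of $H_m$ and $H_{m-z}$. For all but $O((1-x_m)/m^2)$ of the sets $A$, deleting $A$ lowers each of the two densities by at most $c'$. Now apply Lemma~\ref{match}(b).
\end{proof}

\begin{lemma}\label{nest}
Let $N\ge mk+m/4$ and $\Lambda=\sum_{i<m}(1-x_i)=o(m)$, and let $y$ be the number of $i<m$ with $x_i<\kappa$. If there is no rainbow matching, then
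$$mx_m\le(1+o(1))y+O(\min\{1,\Lambda\}/m).$$
In particular, $mx_m=O(\Lambda)$.
\end{lemma}

\begin{proof}
For $y=0$, apply Lemma~\ref{block} to $H_1,\dots,H_{m-1}$: every member of $H_m$ is exceptional.

Let $y\ge1$ and $\xi=x_m$, and note that $y=o(m)$. Suppose $m\xi\ge(1+3\eps)y$ for a small fixed $\eps$. Put $z=y+1+\lceil\sqrt{m\Lambda}\rceil$. We delete $y$ disjoint members of $H_m$, one at a time. Let $\xi'\ge\eps\xi$ be the current density of $H_m$.

By Lemma~\ref{spec}(i), all but an $\eps/2$ proportion of the current members of $H_m$ have the property that deleting them lowers the densities of $H_{m-y-1}$ and $H_{m-z}$ by $O(1/(m\sqrt\xi))$. By the same lemma and Cauchy--Schwarz, deleting such a member lowers $\xi'$ by at most $(1+\eps)/m$ on average. Choose one that does no worse than this. Then $\xi'\ge\xi-(1+\eps)y/m\ge\eps\xi$ throughout. The other two densities fall by $O(y/(m\sqrt\xi))=O(\sqrt{y/m})=o(1)$ in total.

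Lemma~\ref{block} now applies to $H_1,\dots,H_{m-y-1}$ on the remaining vertices. Since $\xi'\ge\eps/m$, some remaining member of $H_m$ is not exceptional. This completes a rainbow matching.
\end{proof}

In the third lemma, $k,r\to\infty$ and $rk\le n\le4rk$. The set $U$ is an interval of $N\ge n/2$ vertices, $a\in\{k-1,k\}$, and $h=\binom{N-a}{k-1}$. Let $A_i$ be the set of the first $a+1$ vertices of $U$ without the $(a+1-i)$-th. A shifted $a$-graph on $U$ that omits $A_i$ has the first $a+1-i$ vertices in all its edges.

\begin{lemma}\label{robust}
Let $G$ be a shifted $a$-graph on $U$ with $A_1\in G$, let $D\subset\binom U{k-1}$, and let $g,E\ge0$ and $\ell=|D|+E$. Suppose that

{\rm(a)} $g=O(\ell/r)$;

{\rm(b)} if $A_t\notin G$, then $g\le n^t$;

{\rm(c)} if $A_i\in G$ and $E\le2h$, then all but $O(E/r)$ of the $(k-1)$-subsets of $U\setminus A_i$ lie in $D$.

\noindent Then $\ell-g\ge h$ for large $k$ and $r$.
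\end{lemma}

\begin{proof}
Otherwise (a) gives $\ell\le2h$ and $g\le C_1h/r$ for a constant $C_1$. Suppose $A_t\in G$ for a fixed $t$. Exactly $h+t\binom{N-a-1}{k-2}\ge h+th/(5r)$ sets of size $k-1$ avoid one of $A_0,\dots,A_t$. By (c), all but at most $E$ of them lie in $D$. So $\ell\ge h+th/(5r)$. It follows that $A_t\notin G$ for $t=\lceil5C_1\rceil$, and so $g\le n^t<h/(5r)$. This contradicts the case $t=1$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.} Suppose there are counterexamples with $k,s\to\infty$. So $\tau(F)>s$, at least $rk$ vertices are non-isolated, and $|F|>\max_i hm_i=(1-o(1))M$. By Theorem~\ref{fk}, $n\le4rk$.

{\bf Claim.} We may assume that $F$ is shifted.

As in~\cite{FF}, we apply shifts until the next one would destroy a hypothesis. Suppose it would make $\tau\le s$. Then some $r$-set, say $[r]$, meets all edges, and each of its vertices is the only vertex of $[r]$ in some edge. Add all $k$-sets with at least two vertices in $[r]$, which keeps $\nu<r$. Shift inside $[r+1,n]$ and then inside $[r]$. The result is shifted, has no isolated vertices, and contains $[s+1,s+k]$, so it has $\tau>s$.

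Suppose instead that the next shift would leave fewer than $rk$ non-isolated vertices. Then we may assume that the non-isolated vertices form $[rk]$, that no edge contains both $rk-1$ and $rk$, and that these two vertices have disjoint links. Shift inside $[rk-2]$. If now $[k-1]+(rk-2)\notin F$, then $|F|\le\binom{rk-3}k+\binom{rk-2}{k-1}<hm_2$. Otherwise $[k-1]+y\in F$ for all $k\le y\le rk$, and these edges survive all further shifts. The final family has $\tau>s$ because $hm_2>em(rk,k,s)$. This proves the claim.

By Theorem~\ref{stab}, all but $o(M)$ edges meet $[s]$, or all but $o(M)$ edges lie in $[rk-1]$. In each case let $g$ be the number of edges outside this cover or clique, and let $\ell$ be the number of its members missing from $F$. Then $g\ge1$ and $\ell=o(M)$.

\medskip
{\bf Case 1: $F$ is close to the cover.} Here $j\ge(\delta_0-o(1))r$. Put $U=[s+1,n]$, $N=n-s$, $P=\binom N{k-1}$ and $h=\binom{N-k}{k-1}$. For $i\le s$, let $H_i$ be the link of $i$ on $U$, with density $x_i$. Edges with two vertices in $[s]$ only help the bound, so we redefine $\ell=\Lambda P$, where $\Lambda=\sum_{i\le s}(1-x_i)=o(r)$. Then $|F|\le em(n,k,s)-\ell+g$, and so $\ell-g<h-1$.

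Let $G$ be the set of edges inside $U$. For $A\in G$, the $H_i$ have no rainbow matching avoiding $A$. Choosing $s$ random disjoint $(k-1)$-subsets of $U\setminus A$ shows that $\ell\ge h$. Hence $g\ge2$.

{\bf Case 1.1: $x_s$ is bounded away from $0$.} Lemma~\ref{block} gives $g=O(\Lambda/r^2)\binom Nk=O(\ell/r)$. Let $D$ be the set of non-edges of $H_s$, and put $E=\ell-|D|$. Conditions (a) and (b) of Lemma~\ref{robust} hold with $a=k$. Condition (c) follows from Lemma~\ref{nest} on $U\setminus A_i$. So $\ell-g\ge h$, a contradiction.

{\bf Case 1.2: $x_s\to0$.} Then $\Lambda\ge1-o(1)$. We first show that $g=o(\ell)$. Let $\xi$ be the density on $U'=[r+1,n]$ of the link $H_r$ of $r$, and let $\zeta$ be the density of $F$ on $U'$. The links of $1,\dots,r$ have no rainbow matching on $U'$, so $\xi=O(\Lambda/r)$ by Lemma~\ref{nest}. Since $g=O(\xi+r\zeta)P$, it suffices to show that $\zeta=o(\Lambda/r)$.

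Suppose $\zeta=\Omega(\Lambda/r)$, so that $\xi=O(\zeta)$. Every link in $F[U']$ is contained in $H_r$. So for a small constant $\beta$, at least half of the edges in $U'$ avoid its first $\beta r$ vertices. Their $(k-1)$-subsets belong to $H_r$, so $H_r$ has density at least $\zeta/2$ on the rest of $U'$. With $z=\lceil\sqrt{r\Lambda}\rceil$, we have $\frac zr\ln(4/\zeta)\to0$ and $x_{r-z}\to1$. Lemma~\ref{match}(b) gives a rainbow matching of the $r$ links, a contradiction.

Thus $(1-o(1))P\le\ell\le(1+o(1))h$. So $h\sim P$ and $x_{s-1}\to1$. After any $2k$ vertices are deleted from $U$, the family $H_{s-1}$ still has density $1-o(1)$, and it has $s-1$ disjoint edges by Lemma~\ref{match}(b). Hence the edges avoiding $[s-1]$ form an intersecting family. It has no common vertex because $\tau(F)>s$. Theorem~\ref{hm} gives $|F|\le hm_1$.

\medskip
{\bf Case 2: $F$ is close to the clique.} Here $j/r\to\delta\le\delta_0$. Put $U=[rk-2]$, $P=\binom{rk-2}{k-1}$ and $h=\binom{sk-1}{k-1}$. Since $|F|>hm_2$ and $|F|>hm_3$,
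\begin{equation}\label{net}
\ell-g<h-j,\qquad\ell-g\le(1-\delta+o(1))P.
\end{equation}
Let $V=[rk-\lceil r/2\rceil]$. For $i\le r$, let $H_i$ be the link on $V$ of the vertex $\max\{rk-r+i,|V|+1\}$, with density $x_i$. These families have no rainbow matching. Indeed, by $(*)$ such a matching could be moved into $[r(k-1)]$ and completed by the last $r$ vertices of $[rk]$. As $\binom{|V|}{k-1}=\Theta(P)$, we have $\sum_{i<r}(1-x_i)=O(\ell/P)=o(r)$. By shiftedness, $F$ has density at most $x_r$ among the $k$-sets outside the clique. So
\begin{equation}\label{gain}
g\le(e^\delta-1+o(1))\,rx_rP.
\end{equation}
Let $D$ be the set of non-edges of the link of $rk-1$ on $U$. Let $E=\ell-|D|$ be the number of non-edges of $F$ inside $U$.

{\bf Case 2.1: $x_{r-1}$ is bounded away from $0$.} Lemma~\ref{nest} with $y=0$ and \eqref{gain} give $g=O(\ell/r)$. Let $G$ be the link of $rk$ on $U$, and take $a=k-1$. Since $A_0\in G$, the $sk$ vertices of $[rk-1]\setminus A_0$ carry no perfect matching. Averaging over random partitions gives $\ell\ge h$. If $A_1\notin G$, then $g\le j$, contrary to \eqref{net}. Otherwise Lemma~\ref{robust} applies. Condition (b) holds by shiftedness. Condition (c) follows from Lemma~\ref{nest} for $H_1,\dots,H_{r-1}$ on $V\setminus A_i$, which is an initial segment of $U\setminus A_i$. So $\ell-g\ge h$, again contrary to \eqref{net}.

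{\bf Case 2.2: $x_{r-2}\to0$.} Let $y\ge2$ be the number of $i<r$ with $x_i<0.05$. Then $y=o(r)$ and $\ell\ge(0.95-o(1))yP$. By Lemma~\ref{nest} and \eqref{gain},
$$\ell-g\ge(1.95-e^\delta-o(1))yP\ge(3.9-2e^\delta-o(1))P.$$
Since $3.9-2e^\delta>1-\delta$ on $[0,\delta_0]$, this contradicts \eqref{net}.

{\bf Case 2.3: $x_{r-1}\to0$ and $x_{r-2}$ is bounded away from $0$.} Lemma~\ref{nest} gives $rx_r\le1+o(1)$. So at most $(\delta+o(1))P$ edges outside the clique have exactly one vertex outside $U$.

If $A\subset V$ and $A\cup\{rk-1,rk\}\in F$, then $H_1,\dots,H_{r-2},H_{r-2}$ have no rainbow matching avoiding $A$. By Lemma~\ref{block}, such sets $A$ have density $O(r^{-2})$. By shiftedness, only $O(r^{-2})\binom nk=o(P)$ edges have two or more vertices outside $U$. Therefore
$$\ell-g\ge(1-\delta-o(1))P+E.$$
Now \eqref{net} gives $E=o(P)$ and $h=\Omega(P)$. The latter means that $k=O(r)$.

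It follows that any $mk$ vertices of $U$, where $m\in\{r-2,r-1\}$, carry a perfect matching. Indeed, the link of the last of them has density $1-o(1)$ on the others. It has $m$ disjoint edges by Lemma~\ref{match}(b), and $(*)$ lets us complete them by the last $m$ vertices.

Consequently no edge has two vertices outside $U$. Moreover, the links of the $j+1$ vertices outside $U$ are pairwise cross-intersecting, and at least two of them are nonempty. We use a theorem of Shi, Frankl and Qian~\cite{SFQ}: if $N\ge2b$, then $t\ge2$ nonempty pairwise cross-intersecting $b$-graphs on $N$ vertices have total size at most
$$\max\left\{\binom Nb-\binom{N-b}b+t-1,\ t\binom{N-1}{b-1}\right\}.$$
With $N=rk-2$, $b=k-1$ and $t\le j+1$, this gives $|F|\le\max\{hm_2,hm_3\}$. This final contradiction proves the theorem.\qed

\section{Concluding remarks}
The proofs use compactness, and we have no explicit value for $C$. They say nothing about bounded $s$ with $k$ large, where even the bound $|F|\le M(n,k,s)$ is not established in general. Large $s$ is essential in Lemma~\ref{stat}, where the effect of deleting an edge must be nearly linear in the vertex weights.

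Theorem~\ref{main} gives the maximum size, but we have not shown that $HM_1$, $HM_2$ and $HM_3$ are the only extremal families. It would also be interesting to describe the next largest families, as Kostochka and Mubayi~\cite{KM} did for large $n$, throughout the range $n\ge k(s+1)$.

\end{document}
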